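\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\car}{\curvearrowright}
\newcommand{\ot}{\mathbin{\bar\otimes}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Tensor decompositions and acylindrical hyperbolicity]{Tensor decompositions of II$_1$ factors arising from products of acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the tensor product decompositions of $L^\infty(X)\rtimes\Gamma$ for every free ergodic probability measure preserving action of a product $\Gamma=\Gamma_1\times\dots\times\Gamma_n$ of icc acylindrically hyperbolic groups. Each decomposition comes from a direct product decomposition of the action, twisted by a circle valued $1$-cocycle, and we determine which twists are equivalent. This strengthens a theorem of Drimbe by removing property (T) and enlarging the class of groups, and it yields unique prime factorization. We also prove that $L(G)$ is prime for every icc acylindrically hyperbolic group $G$, as conjectured by Chifan, Kida and Pant.
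\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A II$_1$ factor is {\it prime} when it is not a tensor product of two II$_1$ factors. The earliest examples, due to S. Popa \cite{Po83} and L. Ge \cite{Ge96}, come from free groups. N. Ozawa established primeness for the factors of hyperbolic groups and of their free ergodic probability measure preserving (pmp) actions \cite{Oz03,Oz04}, and unique prime factorization was discovered by N. Ozawa and S. Popa \cite{OP03}. Free products and groups with positive first $\ell^2$-Betti number were treated in \cite{Pe06,CH08,Ho15}.

A much broader form of negative curvature is {\it acylindrical hyperbolicity} \cite{Os16}. It holds for non-elementary relatively hyperbolic groups, for most mapping class groups, and for $\operatorname{Out}(\mathbb F_n)$, $n\ge2$. I. Chifan, Y. Kida and S. Pant proved primeness for several such groups, including mapping class groups in genus at most two, and conjectured it in general \cite[Conjecture 8.2]{CKP14}. The latest progress known to us is due to I. Chifan, K. Toyosawa and Z. Yang \cite{CTY26}, who settled the case of finitely generated groups hyperbolic relative to finitely many exact subgroups. In a related direction, D. Osin, K. Toyosawa and Z. Yang proved that acylindrically hyperbolic groups are properly proximal \cite{OTY26}.

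For a free ergodic pmp action of a product $\Gamma=\Gamma_1\times\dots\times\Gamma_n$, primeness depends on the action. D. Drimbe \cite{Dr19} studied this problem for a class $\mathcal C$ consisting of icc non-amenable weakly amenable bi-exact groups, free products, and certain wreath products. He showed that a tensor decomposition of $L^\infty(X)\rtimes\Gamma$ yields complementary subproducts $G_1,G_2<\Gamma$ with
$$L^\infty(X)\prec L^\infty(X)^{G_1}\vee L^\infty(X)^{G_2}.$$
When all $\Gamma_i$ have property (T), he showed that the action is a direct product and classified the tensor decompositions. For other groups, Y. Isono and A. Marrakchi obtained factorization results for certain compact and Bernoulli actions \cite{IM19}.

\subsection{Statement of the main results}
We give a complete classification, without property (T), for the following groups.

{\bf Class $\mathcal D$.} This class consists of the countable groups of the following three kinds:
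\begin{enumerate}
\item icc acylindrically hyperbolic groups;
\item icc, non-amenable, weakly amenable, bi-exact groups;
\item wreath products $H_0\wr H$, where $H_0\ne\{1\}$ is amenable and $H$ is non-amenable.
\end{enumerate}
Drimbe's class $\mathcal C$ is obtained by keeping only the free products in (1).

Let $\sigma$ be a free ergodic pmp action of $\Gamma=\Gamma_1\times\dots\times\Gamma_n$ on $(X,\mu)$. Put $A=L^\infty(X)$ and $M=A\rtimes\Gamma$. For $T\subset\{1,\dots,n\}$ with complement $T^c$, write
$$\Gamma_T=\prod_{j\in T}\Gamma_j,\qquad A_T=A^{\Gamma_{T^c}}=L^\infty(X_T),\qquad M_T=A_T\rtimes\Gamma_T.$$
The algebras $A_T$ and $A_{T^c}$ are independent, by ergodicity. We say that $T$ {\it splits the action} if they generate $A$. This means that $\Gamma\car X$ is the product action $\Gamma_T\times\Gamma_{T^c}\car X_T\times X_{T^c}$, and then $M=M_T\ot M_{T^c}$.

A {\it cocycle} is a map $c:\Gamma\to\mathcal U(A)$ with $c_{gh}=c_g\sigma_g(c_h)$. It defines an automorphism $\theta_c$ of $M$ by $\theta_c(au_g)=ac_gu_g$.

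\begin{main}\label{A}
Let $\Gamma_1,\dots,\Gamma_n\in\mathcal D$, let $\Gamma=\Gamma_1\times\dots\times\Gamma_n\car(X,\mu)$ be any free ergodic pmp action, and put $M=L^\infty(X)\rtimes\Gamma$. Let $P_1,P_2$ be II$_1$ factors with $M=P_1\ot P_2$.

Then some non-empty proper subset $T\subset\{1,\dots,n\}$ splits the action, and there are a cocycle $c$, a number $t>0$ and a unitary $u\in M$ such that
$$P_1^t=u\,\theta_c(M_T)\,u^*\quad\text{and}\quad P_2^{1/t}=u\,\theta_c(M_{T^c})\,u^*.$$
If one of the actions $\Gamma_T\car X_T$, $\Gamma_{T^c}\car X_{T^c}$ is strongly ergodic, we may take $c=1$.
\end{main}

Ergodic actions of property (T) groups are strongly ergodic, so Theorem \ref{A} contains both parts of the main theorem of \cite{Dr19}. As far as we know, the conclusion that the action splits is new already for $\mathbb F_2\times\mathbb F_2$.

Some twist is unavoidable, since D. Hoff found exotic decompositions of every tensor product of two II$_1$ factors with property Gamma \cite[Theorem B]{Ho15}. Our next result determines exactly which twists matter. Suppose that $T$ splits the action. A {\it product cocycle} is one of the form $g_1g_2\mapsto c^1_{g_1}c^2_{g_2}$, where $c^1$ and $c^2$ are cocycles for $\Gamma_T\car X_T$ and $\Gamma_{T^c}\car X_{T^c}$. A cocycle is {\it $T$-split} if it is a product cocycle times a coboundary $(\partial b)_g=b\sigma_g(b^*)$, where $b\in\mathcal U(A)$.

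\begin{main}\label{B}
Let $\Gamma\car X$ be as in Theorem \ref{A}. Let $T,S$ be non-empty proper subsets that split the action, and let $c,c'$ be cocycles.
\begin{enumerate}
\item The ordered decompositions $(\theta_c(M_T),\theta_c(M_{T^c}))$ and $(\theta_{c'}(M_S),\theta_{c'}(M_{S^c}))$ agree up to amplification and unitary conjugacy if and only if $T=S$ and $c\overline{c'}$ is $T$-split.
\item All cocycles are $T$-split if and only if at least one of $\Gamma_T\car X_T$ and $\Gamma_{T^c}\car X_{T^c}$ is strongly ergodic.
\end{enumerate}
\end{main}

\begin{mcor}\label{C}
Let $\Gamma\car X$ and $M$ be as in Theorem \ref{A}. Then $M$ is prime if and only if no non-empty proper subset splits the action. In general, there is a unique partition $\{S_1,\dots,S_k\}$ of $\{1,\dots,n\}$ such that $A=A_{S_1}\ot\cdots\ot A_{S_k}$ and every $M_{S_i}$ is a prime II$_1$ factor.

Moreover, if $M=P_1\ot\cdots\ot P_m$ for II$_1$ factors $P_j$, then there are a partition $I_1\sqcup\dots\sqcup I_m=\{1,\dots,k\}$ into non-empty sets, positive numbers with $t_1\cdots t_m=1$, a cocycle $c$ and a unitary $u\in M$ such that
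$$P_j^{t_j}=u\,\theta_c\big(\bar\otimes_{i\in I_j}M_{S_i}\big)\,u^*\quad\text{for all }j.$$
In particular $m\le k$, with equality exactly when all $P_j$ are prime.
\end{mcor}

The geometry enters through the following dichotomy. It assumes neither exactness nor weak amenability of the group, and the base algebra is arbitrary.

\begin{main}\label{D}
Let $G\car(B,\tau)$ be a trace preserving action of a countable acylindrically hyperbolic group. Assume that $M=B\rtimes G=P\ot Q$ for II$_1$ factors $P$ and $Q$.

Then $Q\prec_M B$, or $P$ is amenable relative to $B$ inside $M$.
\end{main}

As a consequence, we confirm the conjecture of Chifan, Kida and Pant.

\begin{mcor}\label{E}
Let $G$ be a countable acylindrically hyperbolic group. Then $L^\infty(X)\rtimes G$ is prime for every free ergodic pmp action $G\car X$. If $G$ is icc, then $L(G)$ is prime.
\end{mcor}

{\bf Comments on the proofs.} For Theorem \ref{D} we use S. Balasubramanya's acylindrical action of $G$ on a quasi-tree \cite{Ba17}. If $Q\nprec B$, a sequence of unitaries in $Q$ gives an operator valued measure on the Stone--\v Cech compactification $\beta G$. Its values on right invariant sets commute with the right action of $P$. This use of right invariance at infinity originates in \cite{Oz03,BIP18,DKEP22}.

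We then count the translates of a fixed pair of half-spaces that separate $1$ from a point of $\beta G$, in the spirit of the counting constructions of \cite{BF02,HO13}. Where the count is finite, we obtain intertwiners of finite trace and conclude that the measure vanishes, unless $P\prec B$. Where it is infinite, we imitate the usual proof that a free group acts amenably on its boundary. The resulting estimates are controlled by $\|\cdot\|_2$ on all of $M$, which is why no approximation property is needed.

For Theorem \ref{A} we first follow the strategy of \cite[Section 4]{Dr19} to get $P_1\prec A\rtimes\Gamma_T$ and $P_2\prec A\rtimes\Gamma_{T^c}$. The new point is that the icc condition turns each intertwining into an inclusion of corners, and that a single partial isometry can implement both inclusions. The splitting of the action is then read off from Fourier coefficients.

\section{Preliminaries}

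\subsection{Terminology}\label{term}
Groups are countable, and tracial von Neumann algebras have separable predual. We write $(M)_1$ for the unit ball of $M$ and $E_N$ for the trace preserving expectation onto $N\subset M$. The basic construction $\langle M,e_N\rangle$ carries its canonical trace $\Tr$. We often use that $(pNp)'\cap pMp=(N'\cap M)p$ for a projection $p\in N$. If $M=B\rtimes G$ and $F\subset G$, then $\Pi_F$ is the orthogonal projection of $L^2(M)$ onto the closed span of $\{Bu_g\mid g\in F\}$.

Two decompositions $M=P_1\ot P_2=Q_1\ot Q_2$ into II$_1$ factors are {\it stably conjugate} if $P_1^t=uQ_1u^*$ and $P_2^{1/t}=uQ_2u^*$ for some $t>0$ and $u\in\mathcal U(M)$, under the usual identification $M=P_1^t\ot P_2^{1/t}$. Equivalently, there are non-zero projections $p_i\in P_i$, $q_i\in Q_i$ and a partial isometry $v$ with
$$v^*v=p_1p_2,\qquad vv^*=q:=q_1q_2,\qquad vP_iv^*=qQ_iq\quad(i=1,2).$$
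To pass from the second form to the first, shrink the projections until each $\tau(q_i)^{-1}$ is an integer, and amplify.

\subsection{Intertwining-by-bimodules}

\begin{theorem}[\cite{Po03}]\label{popa}
Let $P\subset pMp$ and $N\subset M$ be von Neumann subalgebras of a tracial von Neumann algebra, and let $\mathcal G\subset\mathcal U(P)$ be a group generating $P$. These conditions are equivalent, and are denoted $P\prec_M N$:
\begin{enumerate}
\item There are projections $p_0\in P$, $r\in N$, a normal unital $*$-homomorphism $\theta:p_0Pp_0\to rNr$ and a non-zero partial isometry $v\in rMp_0$ with $\theta(x)v=vx$ for all $x\in p_0Pp_0$.
\item No sequence $y_n\in\mathcal G$ satisfies $\|E_N(ay_nb)\|_2\to0$ for all $a,b\in M$.
\item Some non-zero $x\in P'\cap p\langle M,e_N\rangle p$ satisfies $\Tr(x^*x)<\infty$.
\end{enumerate}
\end{theorem}

\begin{lemma}[{\cite[Theorem A.1]{Po01}}]\label{masa}
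Let $A$ be a Cartan subalgebra of a II$_1$ factor $M$, and let $D\subset dMd$ be maximal abelian with $D\prec_M A$. Then there is a non-zero partial isometry $w\in M$ with $w^*w\in D$, $ww^*\in A$ and $wDw^*=Aww^*$.
\end{lemma}

Let $M=A\rtimes\Gamma$ be a II$_1$ factor and let $\Lambda$ be a normal subgroup of $\Gamma$. We call a norm bounded set $\mathcal X\subset M$ {\it $\Lambda$-tight} if for each $\varepsilon>0$ there is a finite $F\subset\Gamma$ with $\|x-\Pi_{F\Lambda}x\|_2\le\varepsilon$ for all $x\in\mathcal X$. Finite sets are $\Lambda$-tight.

\begin{lemma}\label{tight}
Let $\Lambda,\Lambda'$ be normal subgroups of $\Gamma$.
\begin{enumerate}
\item If $P\subset M$ is regular and $P\prec_M A\rtimes\Lambda$, then $(P)_1$ is $\Lambda$-tight.
\item If $p\neq0$ and $P\subset pMp$ is generated by a $\Lambda$-tight group of unitaries, then $P\prec_M A\rtimes\Lambda$.
\item If $\mathcal X$ and $\mathcal Y$ are $\Lambda$-tight, so is $\mathcal X\mathcal Y$.
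\item A set that is $\Lambda$-tight and $\Lambda'$-tight is $(\Lambda\cap\Lambda')$-tight.
\end{enumerate}
\end{lemma}

{\it Proof.} In (1), we have $Pp'\prec_M A\rtimes\Lambda$ for all non-zero projections $p'\in P'\cap M$ by \cite[Lemma 2.4(3)]{DHI16}, and this is equivalent to tightness by \cite[Lemma 2.5]{Va10}. Part (2) follows from Theorem \ref{popa}(2). For (3), note that $\Pi_{F\Lambda}(x)\Pi_{F'\Lambda}(y)$ is supported on $FF'\Lambda$ and that
$$\|xy-\Pi_{F\Lambda}(x)\Pi_{F'\Lambda}(y)\|_2\le\|x-\Pi_{F\Lambda}x\|_2\|y\|+|F|\,\|x\|\,\|y-\Pi_{F'\Lambda}y\|_2.$$
Choose first $F$ and then $F'$. For (4), the set $F\Lambda\cap F'\Lambda'$ is a finite union of cosets of $\Lambda\cap\Lambda'$.\hfill$\blacksquare$

\subsection{Relative amenability}
A subalgebra $P\subset pMp$ is {\it amenable relative to} $N\subset M$ if the trace $\tau|_{pMp}$ extends to a $P$-central positive functional on $p\langle M,e_N\rangle p$ \cite{OP07}. We then write $P\lessdot N$. This property passes to subalgebras, to unitary conjugates, and to reductions by projections of $P$ or of $P'\cap pMp$.

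\begin{lemma}\label{rel}
Let $M$ be a II$_1$ factor and let $N,N_1,N_2\subset M$ be von Neumann subalgebras.
\begin{enumerate}
\item Let $P\subset M$ be regular. If $P\prec_M N$, or if $pPp\lessdot N$ for a non-zero projection $p\in P$, then $P\lessdot N$.
\item Suppose that $N_1$ is regular and $E_{N_1}E_{N_2}=E_{N_2}E_{N_1}$. If $P\subset pMp$ satisfies $P\lessdot N_1$ and $P\lessdot N_2$, then $P\lessdot N_1\cap N_2$.
\item If $P\subset pMp$ satisfies $P\lessdot N$ and $N$ is amenable, then $P$ is amenable.
\end{enumerate}
\end{lemma}

These statements are \cite[Lemmas 2.4(3) and 2.6]{DHI16}, \cite[Proposition 2.7]{PV11} and \cite[Proposition 2.4]{OP07}, respectively.

\section{A dichotomy for acylindrically hyperbolic groups}

This section is devoted to Theorem \ref{D}. Fix an acylindrically hyperbolic group $G$.

\subsection{Half-spaces in a quasi-tree}
By the main theorem of \cite{Ba17}, $G$ has a possibly infinite generating set whose Cayley graph is quasi-isometric to a tree, and on which $G$ acts acylindrically and non-elementarily. Let $d$ be the word metric and let $O(x,r)\subset G$ be the closed ball of radius $r$ about $x$. All paths are edge paths. There are positive integers $\delta$, $L>2\delta$ and $N_0$ with the following properties.
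\begin{itemize}
\item {\it Bottleneck property} (see \cite{Ma05}). If a vertex $a$ lies on a geodesic from $x$ to $y$, then every path from $x$ to $y$ meets $O(a,\delta)$.
\item {\it Acylindricity.} If $d(a,b)\ge L$, then at most $N_0$ elements of $G$ move both $a$ and $b$ by at most $2\delta$.
\end{itemize}

Fix a loxodromic element $s\in G$ and an $s$-invariant quasi-geodesic path $\ell$ through all powers of $s$. By the Morse lemma, the geodesics from $s^{-m}$ to $s^m$ pass uniformly close to $1$. Hence for $m$ large we can choose vertices $a_1,a_2,a_3,a_4$, in this order on such a geodesic, so that $d(a_i,a_{i+1})=L$ and the two tails of $\ell$ starting at $s^{\pm m}$ avoid the balls $O_i=O(a_i,\delta)$. Fix an integer $R\ge1$ with $O_i\subset O(1,R)$ for all $i$.

Let $H_i$ be the set of vertices that can be joined to $s^m$ by a path avoiding $O_i$. A path that avoids $O_i$ cannot enter or leave $H_i$. We have $s^n\in H_i$ and $s^{-n}\notin H_i$ for $n\ge m$, the latter by the bottleneck property.

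We also have $H_{i+1}\subset H_i$. Indeed, suppose that a path ending at $s^m$ avoids $O_{i+1}$ but meets $O_i$. Follow the geodesic from $s^{-m}$ to $a_i$, move inside $O_i$ to that path, and continue to $s^m$. This avoids $O_{i+1}$, contradicting the bottleneck property. Put
$$U'=G\setminus H_1,\qquad U=G\setminus H_2,\qquad V=H_3,\qquad V'=H_4.$$
Then $U'\subset U$, $V'\subset V$ and $U\cap V=\emptyset$. For every $l\in G$,
\begin{equation}\label{cross}
\text{a path avoiding $O(l,R)$ cannot enter or leave $lU$ or $lV$.}
\end{equation}

\begin{lemma}\label{half}
The following hold.
\begin{enumerate}
\item For $x,y\in G$ and integers $a,r\ge0$, at most $N_0(2r+2R+1)^2$ elements $k\in G$ satisfy $x\in kU$, $y\in kV$ and $|d(x,k)-a|\le r$.
\item For each $t\in G$, the sets $U't\setminus U$, $Ut\cap V$ and $V't\setminus V$ are finite.
\item There are $f,h\in G$ with $G=V'\cup fV'$ and $h^nV'\subset U'$ for all $n\ge1$.
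\end{enumerate}
\end{lemma}

{\it Proof.} Fix $i\in\{1,2,3\}$ and a geodesic $[x,y]$. Suppose that $x\notin kH_i$ and $y\in kH_{i+1}$. Then $[x,y]$ contains vertices $x'\in kO_i$ and $x''\in kO_{i+1}$. If $|d(x,k)-a|\le r$, there are at most $(2r+2R+1)^2$ possibilities for $(x',x'')$. If $k$ and $k'$ give the same pair, then $k^{-1}k'$ moves $a_i$ and $a_{i+1}$ by at most $2\delta$. So each pair arises from at most $N_0$ elements. The case $i=2$ is (1).

Since also $d(x,k)\le d(x,y)+R$, only finitely many $k$ satisfy $x\notin kH_i$ and $y\in kH_{i+1}$. Taking $x=1$, $y=t$ and $g=k^{-1}$, we see that $\{g\notin H_i\mid gt\in H_{i+1}\}$ is finite for all $t$ and $i$. This gives (2).

A geodesic between two vertices whose Gromov product at $1$ exceeds $R$ avoids $O(1,R)$. Hence $V'$ contains all vertices in some open neighborhood $\mathcal O_+$ of the attracting point of $s$. Likewise $U'$ contains all vertices in an open neighborhood $\mathcal O_-$ of the repelling point. Take a loxodromic element with no boundary fixed point in common with $s$. Conjugating it by high positive and negative powers of $s$ gives loxodromic elements $s_\pm$ with both fixed points in $\mathcal O_\pm$. By north-south dynamics, $s_+^n(G\setminus V')\subset V'$ and $s_-^n(G\setminus U')\subset U'$ for all $n\ge n_0$, say. Then $f=s_+^{-n_0}$ and $h=s_-^{n_0}$ satisfy (3).\hfill$\blacksquare$

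\subsection{Counting separating translates}
Left and right translations extend to commuting actions of $G$ on $\beta G$. The closure of $F\subset G$ in $\beta G$ is a clopen set $\overline F$. For $x\in G$, $\omega\in\beta G$ and $n\ge1$, define
$$\Sigma(x,\omega)=\{k\in G\mid x\in kU,\ \omega\in k\overline V\},\qquad \kappa(x,\omega)=|\Sigma(x,\omega)|,$$
$$F_n(x,\omega)=\{k\in\Sigma(x,\omega)\mid \kappa(x,k)\le n\}.$$
The function $\kappa$ is Borel, may take the value $\infty$, and satisfies $\kappa(gx,g\omega)=\kappa(x,\omega)$.

\begin{lemma}\label{count}
There is an integer $K$ such that the following hold for all $x,x'\in G$, $\omega\in\beta G$ and $n\ge1$.
\begin{enumerate}
\item $|\Sigma(x,\omega)\triangle\Sigma(x',\omega)|\le Kd(x,x')$.
\item At most $n+K$ elements $k\in\Sigma(x,\omega)$ satisfy $\kappa(k,\omega)\le n$.
\item If $\kappa(x,\omega)=\infty$, then
$$\big||F_n(x,\omega)|-n\big|\le K\quad\text{and}\quad|F_n(x,\omega)\triangle F_n(x',\omega)|\le4K(d(x,x')+1).$$
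\item Let $\omega\notin G$. If $\kappa(1,\omega)<\infty$, then $\sup_{t\in G}\kappa(1,\omega t)<\infty$. If $\kappa(1,\omega)=\infty$, then for all $k,t\in G$ we have $\omega t\in k\overline V$ if and only if $\omega\in k\overline V$.
\end{enumerate}
\end{lemma}

{\it Proof.} Put $K=2N_0(6R+1)^2$. For an integer $a\ge0$, call $\{l\in G\mid |d(x,l)-a|\le2R\}$ the {\it annulus at $a$}. Each finite subset of $\Sigma(x,\omega)$ is contained in $\Sigma(x,y)$ for some $y\in G$. By Lemma \ref{half}(1), each annulus therefore contains at most $K/2$ elements of $\Sigma(x,\omega)$.

(1) We may assume that $d(x,x')=1$. By \eqref{cross}, the set $\Sigma(x,\omega)\setminus\Sigma(x',\omega)$ lies in $O(x,R+1)$, so it has at most $K/2$ elements. The same holds with $x$ and $x'$ exchanged.

For (2) and (3), let $k\in\Sigma(x,\omega)$, $a=d(x,k)$ and $l\in G$. We claim:
\begin{itemize}
\item[(a)] If $d(x,l)<a-2R$, then $l\in\Sigma(x,k)\Leftrightarrow l\in\Sigma(x,\omega)$.
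\item[(b)] If $d(x,l)>a+2R$, then $l\notin\Sigma(x,k)$, and $l\in\Sigma(x,\omega)\Leftrightarrow l\in\Sigma(k,\omega)$.
\end{itemize}
For (a), choose $y\in kV$ such that $y\in lV\Leftrightarrow\omega\in l\overline V$. A geodesic $[x,y]$ contains a vertex $z$ with $d(k,z)\le R$. The path $[k,z]\cup[z,y]$ stays at distance at least $a-R$ from $x$, so it avoids $O(l,R)$. By \eqref{cross}, $k\in lV\Leftrightarrow y\in lV$, which proves (a). In case (b), a geodesic $[x,k]$ avoids $O(l,R)$, so $x\in lU\Leftrightarrow k\in lU$. Both assertions follow, since $U\cap V=\emptyset$.

(2) Among the elements in question, choose $k$ closest to $x$. By (b), each of them lies in the annulus at $d(x,k)$ or in $\Sigma(k,\omega)$.

(3) List $\Sigma(x,\omega)=\{k_1,k_2,\dots\}$ in order of non-decreasing distance from $x$. By (a) and (b), the sets $\Sigma(x,k_i)$ and $\{k_1,\dots,k_i\}$ agree outside the annulus at $d(x,k_i)$. Thus $|\kappa(x,k_i)-i|\le K$, which gives the first inequality.

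Put $r=d(x,x')$ and let $k_i\in F_n(x,\omega)\setminus F_n(x',\omega)$. Either $k_i\notin\Sigma(x',\omega)$, which happens for at most $Kr$ indices, or $\kappa(x',k_i)>n$. In the second case (1) gives $n-Kr<\kappa(x,k_i)\le n$, which happens for at most $Kr+2K$ indices. Since $\kappa(x',\omega)=\infty$ by (1), the second inequality follows by symmetry.

(4) Suppose first that $\omega$ is not in the closure of any ball. For $k,t\in G$, the set of $g$ such that exactly one of $g,gt$ lies in $kV$ is bounded, by \eqref{cross}. Hence $\omega t\in k\overline V\Leftrightarrow\omega\in k\overline V$, and $\kappa(1,\omega t)=\kappa(1,\omega)$.

Suppose now that $\omega\in\overline{O(1,r)}$. We show that $\Sigma(1,\omega t)\subset O(1,r+R)$ for all $t$. This bounds $\kappa(1,\omega t)$ independently of $t$ and so finishes the proof. If $k\in\Sigma(1,\omega t)$ and $d(1,k)>r+R$, then $O(1,r)\subset kU$ by \eqref{cross}. So $\omega t$ belongs to the closure of $k(Ut\cap V)$. This set is finite by Lemma \ref{half}(2), contradicting $\omega\notin G$.\hfill$\blacksquare$

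\subsection{Proof of Theorem \ref{D}}
Assume that $Q\nprec_M B$. By Lemma \ref{rel}(1), we may also assume that $P\nprec_M B$.

It is convenient to use the mirror image of the basic construction. Let $M$ act on $L^2(M)$ on the left, and put $\rho(a)\xi=\xi a$ for $a\in M$. The algebra
$$\mathcal N=B'\cap\mathbb B(L^2(M))=J\langle M,e_B\rangle J$$
contains $\rho(M)$ and all $\Pi_F$. Its canonical trace is given on positive elements by $\Tr(x)=\sum_{g\in G}\langle xu_g,u_g\rangle$. By Theorem \ref{popa}(3),
\begin{equation}\label{noHS}
x\in\rho(P)'\cap\mathcal N\ \text{ and }\ \|x\|_{2,\Tr}<\infty\quad\Longrightarrow\quad x=0.
\end{equation}
We must find a $\rho(P)$-central state $\psi$ on $\mathcal N$ with $\psi\circ\rho=\tau$.

Choose $y_n\in\mathcal U(Q)$ with $\|E_B(ay_nb)\|_2\to0$ for all $a,b\in M$. Let $\mathcal H$ be the Hilbert space ultrapower of $L^2(M)$ along a free ultrafilter $\mathcal V$ on $\mathbb N$. Bounded operators on $L^2(M)$ act diagonally on $\mathcal H$. The isometry $W:L^2(M)\to\mathcal H$ given by $W\xi=(\xi y_n)_n$ intertwines the left actions of $M$ and the right actions of $P$.

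The projections $\Pi_F$ define a representation of $\ell^\infty(G)=C(\beta G)$ on $\mathcal H$. Let $E$ be its regular Borel spectral measure. It commutes with $B$ and $\rho(B)$. By its uniqueness,
$$u_gE(Z)u_g^*=E(gZ)\quad\text{and}\quad\rho(u_g)E(Z)\rho(u_g)^*=E(Zg)$$
for every Borel set $Z\subset\beta G$. Put $\Phi(Z)=W^*E(Z)W\in\mathcal N$. Then $\Phi$ is a countably additive positive operator valued measure with $\Phi(\beta G)=1$, and
\begin{equation}\label{Phi}
u_g\Phi(Z)u_g^*=\Phi(gZ),\qquad \Phi(\overline F)=\lim_{n\to\mathcal V}\rho(y_n)^*\Pi_F\rho(y_n)\ \text{ weakly}.
\end{equation}
Since $\|\Pi_{\{g\}}(ay_n)\|_2=\|E_B(ay_nu_g^*)\|_2\to0$ for $a\in M$, we have $\Phi(G)=0$.

For $a\in M$, the measure $\nu_a=\langle\Phi(\cdot)a,a\rangle$ has total mass $\|a\|_2^2$. By the formula for $\Tr$ and \eqref{Phi}, for every $F\subset G$ and every Borel set $Z$,
\begin{equation}\label{HS}
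\|\Phi(Z)^{1/2}\rho(a)\Pi_F\|_{2,\Tr}^2=\sum_{g\in F}\langle\Phi(Z)u_ga,u_ga\rangle=\int\big|\{g\in F\mid g\omega\in Z\}\big|\,d\nu_a(\omega).
\end{equation}

{\bf Claim 1.} If $Z$ is a right invariant Borel set, then $\Phi(Z)$ commutes with $\rho(P)$.

{\it Proof.} Let $M_0=\operatorname{span}\{Bu_g\mid g\in G\}$ and $a,b\in M$. Since $E(Z)$ commutes with $\rho(M_0)$,
$$\langle E(Z)\rho(x)Wa,Wb\rangle=\langle E(Z)Wa,\rho(x^*)Wb\rangle$$
for $x\in M_0$. We have $\|\rho(x)Wa\|\le\|a\|\|x\|_2$ for all $x\in M$, and similarly for $b$. So the identity extends to all $x\in M$. For $x\in P$ it reads $\langle\Phi(Z)\rho(x)a,b\rangle=\langle\Phi(Z)a,\rho(x^*)b\rangle$.\hfill$\square$

Partition $\beta G\setminus G$ into the set $\Omega_0$ where $\kappa(1,\cdot)$ is finite and the set $\Omega_\infty$ where it is infinite. Both are left and right invariant, by Lemma \ref{count}(1) and (4).

{\bf Claim 2.} $\Phi(\Omega_0)=0$.

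{\it Proof.} Consider the right invariant Borel sets
$$Y=\{\omega\mid \omega t\in\overline U\text{ for all }t\in G\},$$
$$Z_m=\{\omega\mid\omega t\in\overline V\text{ and }\kappa(1,\omega t)\le m\text{ for all }t\in G\}.$$
The sets $Z_m$ increase with $m$. Lemmas \ref{half}(2) and \ref{count}(4) give
\begin{equation}\label{cover}
\overline{U'}\cap\Omega_0\subset Y\quad\text{and}\quad\overline{V'}\cap\Omega_0\subset\bigcup_mZ_m.
\end{equation}
If $g\in U$ and $g\omega\in Z_m$, then $k=g^{-1}$ satisfies $k\in\Sigma(1,\omega)$ and $\kappa(k,\omega)\le m$. Hence \eqref{HS} and Lemma \ref{count}(2) imply
$$\Tr\big(\Phi(Z_m)^{1/2}\rho(a)\Pi_U\rho(a)^*\Phi(Z_m)^{1/2}\big)\le m+K\quad\text{for all }a\in\mathcal U(M).$$
Fix $v\in\mathcal U(Q)$ and take $a=y_n^*v$, so that $\rho(a)=\rho(v)\rho(y_n)^*$. The trace is weakly lower semicontinuous on positive operators. Letting $n\to\mathcal V$ and using \eqref{Phi} and $\Phi(Y)\le\Phi(\overline U)$, we get
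$$\|\Phi(Z_m)^{1/2}\rho(v)\Phi(Y)^{1/2}\|_{2,\Tr}^2\le m+K.$$
This operator commutes with $\rho(P)$ by Claim 1, so it vanishes by \eqref{noHS}. Since $\rho(P)$ commutes with $\Phi(Y)$ and $M=P\ot Q$, it follows that
\begin{equation}\label{orth}
\Phi(Z_m)\rho(a)\Phi(Y)=0\quad\text{for all }a\in M\text{ and all }m.
\end{equation}

For $F\subset G$, let $p(F)$ be the projection onto the closed span of $\rho(M)\Phi(\overline F\cap\Omega_0)L^2(M)$. It belongs to $\rho(M)'=M$, increases with $F$, and satisfies $p(gF)=u_gp(F)u_g^*$. By \eqref{cover} and \eqref{orth}, $p(U')p(V')=0$.

Let $f,h$ be as in Lemma \ref{half}(3). Then the projections $p(h^nV')\in M$, $n\ge0$, are pairwise orthogonal and have the same trace. Hence $p(V')=0$, that is, $\Phi(\overline{V'}\cap\Omega_0)=0$. As $\beta G=\overline{V'}\cup f\overline{V'}$, the claim follows from equivariance.\hfill$\square$

Thus every $\nu_a$ is concentrated on $\Omega_\infty$. The set $\overline V\cap\Omega_\infty$ is right invariant by Lemma \ref{count}(4). So $S=\Phi(\overline V)^{1/2}$ commutes with $\rho(P)$. For $n\ge1$ and $a\in M$, put
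$$U_n=\{g\in U\mid\kappa(g,1)\le n\},\qquad\eta_n(a)=n^{-1/2}S\rho(a)\Pi_{U_n},\qquad\xi_n=\eta_n(1).$$
For $t\in G$ we have $\{g\in U_nt^{-1}\mid g\omega\in\overline V\}=F_n(t,\omega)^{-1}$. By \eqref{HS} and Lemma \ref{count}(3),
\begin{equation}\label{norm}
\|\eta_n(a)\|_{2,\Tr}^2=\frac1n\int|F_n(1,\omega)|\,d\nu_a(\omega)\longrightarrow\|a\|_2^2\quad\text{for all }a\in M.
\end{equation}
If $a\in Bu_t$, then $\Pi_{U_n}\rho(a)=\rho(a)\Pi_{U_nt^{-1}}$, and the same results give
\begin{equation}\label{folner}
\|\eta_n(a)-\xi_n\rho(a)\|_{2,\Tr}^2=\frac1n\int|F_n(1,\omega)\triangle F_n(t,\omega)|\,d\nu_a(\omega)\longrightarrow0.
\end{equation}
By linearity, $\|\eta_n(a)-\xi_n\rho(a)\|_{2,\Tr}\to0$ for all $a\in M_0$.

{\bf Claim 3.} $\|\rho(u)\xi_n\xi_n^*\rho(u)^*-\xi_n\xi_n^*\|_{1,\Tr}\to0$ for all $u\in\mathcal U(P)$.

{\it Proof.} Let $0<\varepsilon<1$. By Kaplansky's theorem, choose $a\in M_0$ with $\|a\|\le1$ and $\|u-a\|_2\le\varepsilon$. Since $\rho(u)\xi_n=\eta_n(u)$, relations \eqref{norm} and \eqref{folner} give
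$$\limsup_n\|\rho(u)\xi_n-\xi_n\rho(a)\|_{2,\Tr}\le\varepsilon,\qquad\lim_n\|\xi_n\rho(a)\|_{2,\Tr}=\|a\|_2.$$
Therefore
$$\limsup_n\|\rho(u)\xi_n\xi_n^*\rho(u)^*-\xi_n\rho(a)\rho(a)^*\xi_n^*\|_{1,\Tr}\le2\varepsilon.$$
The operator $\xi_n\xi_n^*-\xi_n\rho(a)\rho(a)^*\xi_n^*$ is positive, and its trace tends to $1-\|a\|_2^2\le2\varepsilon$. So the upper limit of the quantity in the claim is at most $4\varepsilon$.\hfill$\square$

Define normal positive functionals on $\mathcal N$ by $\varphi_n(x)=\Tr(\xi_n^*x\xi_n)$. They are asymptotically $\rho(P)$-central in norm, by Claim 3. For $x\in P$ we have $\varphi_n(\rho(xx^*))=\|\eta_n(x)\|^2_{2,\Tr}\to\tau(xx^*)$. Hence $\varphi_n\circ\rho\circ E_P\to\tau$ pointwise on $M$.

Since $Q'\cap M=P$, for each $b\in L^1(M)$ the element $E_P(b)$ lies in the $\|\cdot\|_1$-closed convex hull of $\{vbv^*\mid v\in\mathcal U(Q)\}$. Apply this to the density of $\varphi_n\circ\rho$. We obtain convex combinations $\psi_n$ of the functionals $\varphi_n\circ\Ad\rho(v)$, $v\in\mathcal U(Q)$, with
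$$\|\psi_n\circ\rho-\varphi_n\circ\rho\circ E_P\|\le1/n.$$
The $\psi_n$ are still asymptotically $\rho(P)$-central, because $P$ and $Q$ commute. Any weak$^*$ limit point $\psi$ is a $\rho(P)$-central state with $\psi\circ\rho=\tau$.\hfill$\blacksquare$

\begin{corollary}\label{dich}
Let $G\in\mathcal D$ act on a tracial von Neumann algebra $B$, preserving the trace. If $B\rtimes G=P\ot Q$ for II$_1$ factors $P,Q$, then $Q\prec B$ or $P\lessdot B$.
\end{corollary}

{\it Proof.} For groups of the first kind this is Theorem \ref{D}. The other groups belong to $\mathcal C$. For them, \cite[Corollary 2.14]{Dr19}, which rests on \cite{PV12,IPV10}, states that $Q\prec B$ or $Pp_0\lessdot B$ for some non-zero projection $p_0$ commuting with the normalizer of $P$. Here $P$ is regular in a factor, so $p_0=1$.\hfill$\blacksquare$

\section{From intertwining of tensor factors to product actions}

In this section the groups are only assumed icc, and the trivial group counts as icc. We begin with a sharper form of \cite[Proposition 2.4]{CKP14} in our setting: the finite index inclusion obtained there becomes an equality. The proof uses the comultiplication of \cite{PV09}.

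\begin{lemma}\label{straight}
Let $M=N\rtimes G$ be a II$_1$ factor, where $G$ is icc and $N'\cap M\subset N$. Let $M=P\ot Q$ for II$_1$ factors $P,Q$ with $P\prec_M N$.

Then for all non-zero projections $p\in P$ and $q\in Q$ of sufficiently small trace, there are a partial isometry $v\in M$ and a von Neumann subalgebra $D\subset qQq$ such that
$$v^*v=pq,\qquad vv^*\in N,\qquad v^*Nv=pPp\ot D.$$
\end{lemma}

{\it Proof.} Take $\theta:p_0Pp_0\to rNr$ and $v_0\in rMp_0$ as in Theorem \ref{popa}(1). Then $v_0^*v_0=p_0q_0$ for a projection $q_0\in Q$. Put
$$R=\theta(p_0Pp_0),\qquad C=R'\cap rMr,\qquad f=v_0v_0^*\in C.$$
Then $fCf=v_0Qv_0^*$ and $fMf=Rf\vee fCf$. Let $z$ be the central support of $f$ in $C$, so that $Cz$ is a II$_1$ factor. Write $z=\sum_iw_iw_i^*$ with partial isometries $w_i\in C$ such that $w_i^*w_i\le f$. This shows that $zMz\subset R\vee C$, and hence $zMz=Rz\ot Cz$.

We claim that $z\in N$. Define $\Delta:M\to M\ot L(G)$ by $\Delta(au_g)=au_g\otimes u_g$ for $a\in N$. If $y=\sum_gy_g\otimes u_g$ commutes with $\Delta(M)$, then $g\mapsto\|y_g\|_2$ is conjugation invariant. As $G$ is icc, $y=y_1\otimes1$, and $y_1$ is central in $M$. Thus $\Delta(M)'\cap(M\ot L(G))=\mathbb C$.

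The maps $\Pi_{\{g\}}$ are $N$-bimodular, so they preserve $C$. It follows that $z\otimes1$ commutes with $\Delta(C)$. It also commutes with $\Delta(R)=R\otimes1$. Therefore $e=(z\otimes1)\Delta(z)$ is a projection in
$$\Delta(zMz)'\cap\Delta(z)(M\ot L(G))\Delta(z)=\mathbb C\Delta(z).$$
Its trace is $\tau(zE_N(z))=\|E_N(z)\|_2^2>0$. So $e=\Delta(z)$ and $\|E_N(z)\|_2^2=\tau(z)$, which proves the claim.

Since $E_N$ is $R$-bimodular, it maps $Cz$ onto $D_0=Cz\cap N$. Hence
\begin{equation}\label{zNz}
zNz=Rz\ot D_0.
\end{equation}
Moreover $D_0'\cap Cz\subset(N'\cap M)z\subset N$, so $D_0'\cap Cz\subset D_0$. A minimal projection $d$ of $D_0$ would satisfy $dCd=(D_0'\cap Cz)d=\mathbb Cd$, which is impossible. So $D_0$ is diffuse.

Suppose now that $\tau(p)\le\tau(p_0)$ and $\tau(q)\le\tau(q_0)$. After conjugating by unitaries of $P$ and $Q$, we may assume that $p\le p_0$ and $q\le q_0$. Choose a partial isometry $w\in Cz$ with $w^*w=v_0qv_0^*$ and $d:=ww^*\in D_0$. Then $v=wv_0p$ satisfies $v^*v=pq$ and $vv^*=\theta(p)d\in N$. Also $vPv^*=\theta(pPp)d$ and $vQv^*=\theta(p)\,dCd$. The conclusion follows from \eqref{zNz}.\hfill$\blacksquare$

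The next result strengthens \cite[Theorem 3.2]{Dr19}.

\begin{theorem}\label{split}
Let $G_1,G_2$ be icc groups and let $G_1\times G_2\car(X,\mu)$ be a free ergodic pmp action. Put $A=L^\infty(X)$, $A_1=A^{G_2}$, $A_2=A^{G_1}$ and $M_i=A_i\rtimes G_i$. Assume that $M=A\rtimes(G_1\times G_2)=P_1\ot P_2$ for II$_1$ factors with $P_i\prec_M A\rtimes G_i$, $i=1,2$.

Then $A=A_1\ot A_2$, and $(P_1,P_2)$ is stably conjugate to $(\theta_c(M_1),\theta_c(M_2))$ for some cocycle $c$.
\end{theorem}

{\it Proof.} Put $N_i=A\rtimes G_i$. Then $M=N_1\rtimes G_2=N_2\rtimes G_1$. By freeness, $N_1'\cap M=A_2$ and $N_2'\cap M=A_1$. Apply Lemma \ref{straight} twice, with the same small projections $p_i\in P_i$, and write $p=p_1p_2$. We get subalgebras $D_i\subset p_iP_ip_i$ and partial isometries $v_i$ such that $v_i^*v_i=p$, $v_iv_i^*\in N_i$ and
\begin{equation}\label{two}
v_1^*N_1v_1=p_1P_1p_1\ot D_2,\qquad v_2^*N_2v_2=D_1\ot p_2P_2p_2.
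\end{equation}
The intersection of these two algebras is $D=D_1\ot D_2$.

{\bf Claim 1.} We may assume that $D$ is maximal abelian in $pMp$ and that $Dd\prec_M A$ for all non-zero projections $d\in D$.

{\it Proof.} The unit ball of $p_1D_2$ is contained in $v_1^*(N_1)_1v_1$ and in $p_1(P_2)_1$. By Lemma \ref{tight}, it is $G_1$-tight and $G_2$-tight, hence $\{1\}$-tight. The same holds for $D_1p_2$. In particular both algebras intertwine into $A$, so each $D_i$ contains a non-zero abelian projection $p_i'$. Replacing $p_i$, $D_i$, $v_i$ by $p_i'$, $p_i'D_ip_i'$, $v_ip_1'p_2'$ preserves all the relations above. So we may assume that $D_1$ and $D_2$ are abelian.

Since $N_i'\cap M\subset N_i$, each algebra in \eqref{two} contains its relative commutant in $pMp$. Hence $D_i$ is maximal abelian in $p_iP_ip_i$, and $D$ is maximal abelian in $pMp$. Finally, $Dd$ is generated by the group $\mathcal U(D_1)\mathcal U(D_2)d$, which is $\{1\}$-tight by Lemma \ref{tight}(3).\hfill$\square$

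{\bf Claim 2.} The space $\mathcal E=N_1v_1\cap N_2v_2$ contains a partial isometry $v$ with $v^*v=p$.

{\it Proof.} The space $\mathcal E$ is weakly closed, and $x^*y\in D$ for all $x,y\in\mathcal E$. Take a maximal family of non-zero partial isometries $w_k\in\mathcal E$ whose initial projections $d_k\in D$ are pairwise orthogonal. For $k\ne l$ we have $w_k^*w_l\in d_kDd_l=\{0\}$. So $v=\sum_kw_k$ is a partial isometry in $\mathcal E$.

Suppose that $d=p-v^*v\ne0$. By Claim 1 and Lemma \ref{masa}, there is a non-zero partial isometry $w$ with $w^*w\in Dd$, $e:=ww^*\in A$ and $wDw^*=Ae$. Put $s=v_1w^*$. Then $s^*s=e$ and $sAs^*\subset v_1Dv_1^*\subset N_1$.

Write $s=\sum_{g\in G_2}s_g$ with $s_g\in N_1u_g$. For $a\in Ae$, the relation $(sas^*)s=sa$ gives $(sas^*)s_g=s_ga$. In particular $ss^*s_g=s_ge=s_g$. Also $s^*s_g\in eMe$ commutes with $Ae$, so $s^*s_g\in Ae$. Choose $g_2\in G_2$ with $s_{g_2}\ne0$. Then $b=s^*s_{g_2}$ is a non-zero element of $Ae$ with $sb\in N_1u_{g_2}$. Multiplying on the right by an element of $A$, we find a non-zero projection $e'\in Ae$ with $se'\in N_1u_{g_2}$.

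Replace $w$ by $e'w$, so that $v_1w^*\in N_1u_{g_2}$. Repeating the argument with $v_2$, we shrink $w$ again so that also $v_2w^*\in N_2u_{g_1}$ for some $g_1\in G_1$. Then $w'=u_{g_1g_2}w$ satisfies $w'v_i^*\in N_i$ for $i=1,2$. Thus $w'\in\mathcal E$ and $0\ne w'^*w'\le d$, contradicting maximality.\hfill$\square$

Put $z=vv^*$ and $R_i=vP_iv^*$. The partial isometry $vv_i^*\in N_i$ has initial projection $v_iv_i^*$ and final projection $z$. Hence $z\in N_1\cap N_2=A$ and $v^*N_iv=v_i^*N_iv_i$. The centers of $zN_1z$ and $zN_2z$ are $A_2z$ and $A_1z$. So \eqref{two} gives $vD_iv^*=A_iz\subset R_i$ and
\begin{equation}\label{four}
\begin{gathered}
zMz=R_1\ot R_2,\qquad Az=A_1z\ot A_2z,\\
zN_1z=R_1\ot A_2z,\qquad zN_2z=A_1z\ot R_2.
\end{gathered}
\end{equation}

{\bf Claim 3.} We have $z=z_1z_2$ for some projections $z_i\in A_i$, and $A=A_1\ot A_2$.

{\it Proof.} Let $g_i\in G_i$ and $g=g_1g_2$. For $x_i\in R_i\subset zN_iz$ we have
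$$\Pi_{\{g\}}(x_1x_2)=\Pi_{\{g_1\}}(x_1)\,\Pi_{\{g_2\}}(x_2)\quad\text{and}\quad\Pi_{\{g_1\}}(x_1)\in Au_{g_1}z=\sigma_{g_1}(z)Au_{g_1}.$$
These products span a dense subspace of $zMz$. Hence $\Pi_{\{g\}}(x)=\sigma_{g_1}(z)\Pi_{\{g\}}(x)$ for all $x\in zMz$. For $x=zu_gz$ this says $z\sigma_g(z)\le\sigma_{g_1}(z)$, or equivalently
$$\sigma_{g_1^{-1}}(z)\,\sigma_{g_2}(z)\le z.$$
Put $z_1=\bigvee_{g_2\in G_2}\sigma_{g_2}(z)\in A_1$ and $z_2=\bigvee_{g_1\in G_1}\sigma_{g_1}(z)\in A_2$. We get $z_1z_2\le z$, and the reverse inequality is clear.

Now \eqref{four} shows that $Az\subset A_1\vee A_2$. The algebra $A_1\vee A_2$ is globally invariant, so ergodicity gives $A=A_1\vee A_2=A_1\ot A_2$.\hfill$\square$

Therefore $M=M_1\ot M_2$, and $zN_1z=z_1M_1z_1\ot A_2z_2$. Comparing with \eqref{four}, multiplication defines an isomorphism
$$R_1\ot A_2z_2\longrightarrow z_1M_1z_1\ot A_2z_2$$
that is the identity on the center $A_2z_2$. It disintegrates into a field of isomorphisms $R_1\to z_1M_1z_1$ \cite[Theorem IV.8.23]{Ta01}. By separability, almost all of them send $az$ to $az_1$ for every $a\in A_1$. Let $\beta_1:z_1M_1z_1\to R_1$ be the inverse of one such isomorphism, and construct $\beta_2:z_2M_2z_2\to R_2$ in the same way. Then $\beta=\beta_1\otimes\beta_2$ is an automorphism of $zMz$ that fixes $Az$ pointwise.

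By ergodicity, there are partial isometries $w_k=e_ku_{g_k}$ such that the projections $e_k\in A$ sum to $1$, $w_0=z$ and $w_k^*w_k\le z$. As $\beta$ fixes each $w_k^*w_k$, the formula
$$\theta(x)=\sum_{k,l}w_k\,\beta(w_k^*xw_l)\,w_l^*$$
extends $\beta$ to an automorphism of $M$ that fixes $A$ pointwise. Then $c_g=\theta(u_g)u_g^*\in A'\cap M=A$ is a cocycle and $\theta=\theta_c$. We have $z_i=\theta_c(z_i)\in\theta_c(M_i)$ and $vP_iv^*=R_i=z\theta_c(M_i)z$. By Section \ref{term}, the two decompositions are stably conjugate.\hfill$\blacksquare$

\section{Proofs of the main results}

We return to the notation of the introduction. Put $N_T=A\rtimes\Gamma_T$ and $B_j=N_{\{j\}^c}$, so that $M=B_j\rtimes\Gamma_j$. The following proposition extends \cite[Proposition 4.1]{Dr19} to the class $\mathcal D$. The idea of showing that $\Gamma_{T_1\cap T_2}$ is amenable is taken from there.

\begin{proposition}\label{start}
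Under the assumptions of Theorem \ref{A}, there is a non-empty proper subset $T\subset\{1,\dots,n\}$ with $P_1\prec_M N_T$ and $P_2\prec_M N_{T^c}$.
\end{proposition}

{\it Proof.} Let $T_i=\{j\mid P_i\nprec_M B_j\}$. By Lemma \ref{tight}, $P_i\prec_M N_{T_i}$. A II$_1$ factor does not intertwine into $A$, so $T_i\ne\emptyset$. It suffices to show that $T_1\cap T_2=\emptyset$, since we can then take $T=T_1$.

Apply Lemma \ref{straight} to $M=N_{T_1}\rtimes\Gamma_{T_1^c}$. We get a partial isometry $v$ with $vv^*\in N_{T_1}$ and $v^*N_{T_1}v=pP_1p\ot D$, where $D\subset qP_2q$. We check that $pD\lessdot B_j$ for every $j$. If $j\notin T_1$, this holds because $vDv^*\subset N_{T_1}\subset B_j$. If $j\in T_1$, it holds because $P_2\lessdot B_j$, by Corollary \ref{dich}. By Lemma \ref{rel}(2) we get $pD\lessdot A$, so $D$ is amenable.

Let $\psi$ be a $D$-central positive functional on $q\mathbb B(L^2(P_2))q$ that extends the trace of $qP_2q$. Since $\langle M,e_{P_1}\rangle=P_1\ot\mathbb B(L^2(P_2))$, the functional $\psi\circ(\tau\otimes\mathrm{id})$ shows that $pP_1p\ot D\lessdot P_1$. So a corner of $N_{T_1}$ is amenable relative to $P_1$, and Lemma \ref{rel}(1) gives $N_{T_1}\lessdot P_1$. By symmetry, $N_{T_2}\lessdot P_2$.

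Lemma \ref{rel}(2) now gives $L(\Gamma_{T_1\cap T_2})\lessdot P_1\cap P_2=\mathbb C$. Since all $\Gamma_j$ are non-amenable, $T_1\cap T_2=\emptyset$.\hfill$\blacksquare$

\medskip
{\it Proof of Theorem \ref{B}.} Write $G_1=\Gamma_T$, $G_2=\Gamma_{T^c}$, and use $X_i$, $A_i$, $M_i$ accordingly. We start with an observation. Suppose that $c^1$ is a cocycle for $G_1\car X_1$ and that a unitary $b\in A$ satisfies
\begin{equation}\label{untwist}
c_g\sigma_g(b)=c^1_g\,b\quad\text{for all }g\in G_1.
\end{equation}
Then $c$ is $T$-split. Indeed, the cocycle $\tilde c_g=b^*c_g\sigma_g(b)$ equals $c^1$ on $G_1$. For $g\in G_1$ and $h\in G_2$ we have $\tilde c_g\sigma_g(\tilde c_h)=\tilde c_h\sigma_h(\tilde c_g)=\tilde c_h\tilde c_g$. So $\tilde c_h\in A_2$, and $\tilde c$ is a product cocycle.

(1) We have $T=\{j\mid\theta_c(M_T)\nprec_M B_j\}$, and this set is invariant under stable conjugacy. So we may assume that $S=T$. After applying $\theta_{c'}^{-1}$, we may also assume that $c'=1$. If $c=\partial b\cdot c^1c^2$ is $T$-split, then $\theta_c=\Ad(b)\circ(\theta_{c^1}\otimes\theta_{c^2})$, and the decompositions are unitarily conjugate.

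Conversely, stable conjugacy implies $\theta_c(M_1)\prec_M M_1$. By Theorem \ref{popa}(3), there is a non-zero $\theta_c(M_1)$-central vector in
$$L^2(\langle M,e_{M_1}\rangle)=L^2(M_1)\otimes\mathrm{HS}(L^2(M_2)),$$
where $\mathrm{HS}$ denotes the Hilbert--Schmidt operators. This vector commutes with the maximal abelian subalgebra $A_1\subset M_1$, so it lies in $L^2(X_1)\otimes\mathrm{HS}(L^2(M_2))$. As an $A_2$-bimodule, $\mathrm{HS}(L^2(M_2))$ is a multiple of $L^2(X_2\times X_2)$. Taking a component, we find a non-zero $\zeta\in L^2(X_1\times X_2\times X_2)$ with
$$\zeta(x,y,y')=c_g(x,y)\,\overline{c_g(x,y')}\,\zeta(g^{-1}x,y,y')\quad\text{for all }g\in G_1.$$
By Fubini's theorem, we can fix $y'$ so that these relations hold for almost all $(x,y)$, the function $\zeta(\cdot,\cdot,y')$ is non-zero, and $c^1_g=c_g(\cdot,y')$ is a cocycle for $G_1\car X_1$. The polar part of $\zeta(\cdot,\cdot,y')$ is then a non-zero partial isometry $b\in A$ satisfying \eqref{untwist}.

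The solutions $b\in A$ of \eqref{untwist} form a weakly closed $A_2$-module, and they satisfy $|b|\in A_2$. By the cocycle identity, this module is invariant under $b\mapsto c_h\sigma_h(b)$ for $h\in G_2$. Since $G_2\car X_2$ is ergodic, we can patch together a unitary solution. Hence $c$ is $T$-split.

(2) For any pmp action, the cocycles form a Polish group $Z^1$ under pointwise $\|\cdot\|_2$-convergence. Assume that $G_1\car X_1$ is strongly ergodic. Then its coboundaries form a closed subgroup of $Z^1(G_1\car X_1)$ \cite{Sc80}, so the quotient is Polish.

Given a cocycle $c$ and $y\in X_2$, put $c^y=(c_g(\cdot,y))_{g\in G_1}$. The identity $c_g\sigma_g(c_h)=c_h\sigma_h(c_g)$ shows that the cohomology class of $c^y$ is a $G_2$-invariant function of $y$. It is therefore almost everywhere equal to the class of a single cocycle $c^1$. A measurable selection gives $b\in\mathcal U(A)$ satisfying \eqref{untwist}, so $c$ is $T$-split. The case of $G_2\car X_2$ is symmetric.

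Now assume that neither action is strongly ergodic (compare \cite[Theorem B]{Ho15}). Choose asymptotically invariant projections $e_n\in A_1$ and $f_n\in A_2$ whose traces stay away from $0$ and $1$. The unitaries $w_n=1-2e_nf_n$ satisfy $\partial w_n\to1$. Suppose that all cocycles are $T$-split. Then
$$\mathcal U(A)\times Z^1(G_1\car X_1)\times Z^1(G_2\car X_2)\to Z^1(\Gamma\car X),\qquad(b,c^1,c^2)\mapsto\partial b\cdot c^1c^2,$$
is a continuous surjective homomorphism of Polish groups, and so it is open. Hence there are unitaries $b_n\to1$ such that $\partial w_n'$ is a product cocycle, where $w_n'=w_nb_n^*$.

The function $w_n'(x,y)\overline{w_n'(x,y')}$ is then $G_1$-invariant, hence independent of $x$. So $w'_n$ has rank one as a kernel on $X_1\times X_2$. On the other hand, the kernel $w_n$ has two non-zero singular values. Both are at most $1$, and their product is
$$2\big(\tau(e_n)\tau(1-e_n)\tau(f_n)\tau(1-f_n)\big)^{1/2},$$
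which stays away from $0$. This contradicts $\|w_n-w_n'\|_2\to0$.\hfill$\blacksquare$

\medskip
{\it Proof of Theorem \ref{A}.} Take $T$ from Proposition \ref{start} and apply Theorem \ref{split} to $G_1=\Gamma_T$ and $G_2=\Gamma_{T^c}$. The last assertion follows from Theorem \ref{B}.\hfill$\blacksquare$

\medskip
{\it Proof of Corollary \ref{C}.} The primeness criterion is immediate from Theorem \ref{A}. Suppose that $T$ splits the action, and let $S$ be any subset. Taking $\Gamma_{S^c}$-fixed points in $A_T\ot A_{T^c}$ gives
$$A_S=A_{S\cap T}\ot A_{S\setminus T}.$$
If $S$ also splits the action, then $A$ is generated by $A_{S\cap T}$, $A_{S\setminus T}$ and $A_{S^c}$. The last two algebras lie in $A_{(S\cap T)^c}$, so $S\cap T$ splits the action. Thus the splitting sets form a Boolean algebra. Let $S_1,\dots,S_k$ be its atoms. The displayed formula gives $A=A_{S_1}\ot\cdots\ot A_{S_k}$.

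A subset of a splitting set $S$ splits $\Gamma_S\car X_S$ if and only if it splits $\Gamma\car X$. By the primeness criterion, for a non-empty splitting set $S$ the factor $M_S$ is prime exactly when $S$ is an atom. This proves the existence and uniqueness of the partition.

For the moreover part, apply Theorem \ref{A} to $P_1$ and $P_2\ot\cdots\ot P_m$. Up to an automorphism of the form $\Ad(u)\circ\theta_c$, we get $P_1^t=M_T$ and $P_2^{1/t}\ot P_3\ot\cdots\ot P_m=M_{T^c}$, where $T$ is a union of atoms. Automorphisms of this form constitute a group, and each cocycle for $\Gamma_{T^c}\car X_{T^c}$ extends to a cocycle for $\Gamma\car X$ that is trivial on $\Gamma_T$. We conclude by induction on $m$.\hfill$\blacksquare$

\medskip
{\it Proof of Corollary \ref{E}.} Let $B=L^\infty(X)$ or $B=\mathbb C$, and suppose that $B\rtimes G=P\ot Q$ for II$_1$ factors $P,Q$. Neither factor intertwines into the abelian algebra $B$. By Theorem \ref{D} and Lemma \ref{rel}(3), both are amenable. Then $B\rtimes G$ is amenable, and hence so is $G$. But acylindrically hyperbolic groups contain non-abelian free subgroups, a contradiction.\hfill$\blacksquare$

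\begin{thebibliography}{DKEP22}

\bibitem[Ba17]{Ba17} S. H. Balasubramanya: {\it Acylindrical group actions on quasi-trees}, Algebr. Geom. Topol. {\bf 17} (2017), 2145--2176.

\bibitem[BF02]{BF02} M. Bestvina, K. Fujiwara: {\it Bounded cohomology of subgroups of mapping class groups}, Geom. Topol. {\bf 6} (2002), 69--89.

\bibitem[BIP18]{BIP18} R. Boutonnet, A. Ioana, J. Peterson: {\it Properly proximal groups and their von Neumann algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 54} (2021), 445--482.

\bibitem[CH08]{CH08} I. Chifan, C. Houdayer: {\it Bass-Serre rigidity results in von Neumann algebras}, Duke Math. J. {\bf 153} (2010), 23--54.

\bibitem[CKP14]{CKP14} I. Chifan, Y. Kida, S. Pant: {\it Primeness results for von Neumann algebras associated with surface braid groups}, Int. Math. Res. Not. (2016); arXiv:1412.8025.

\bibitem[CTY26]{CTY26} I. Chifan, K. Toyosawa, Z. Yang: {\it Relative biexactness for relative hyperbolic groups and some applications}, arXiv:2608.23991.

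\bibitem[DHI16]{DHI16} D. Drimbe, D. Hoff, A. Ioana: {\it Prime II$_1$ factors arising from irreducible lattices in products of rank one simple Lie groups}, J. Reine Angew. Math. {\bf 757} (2019), 197--246.

\bibitem[DKEP22]{DKEP22} C. Ding, S. Kunnawalkam Elayavalli, J. Peterson: {\it Properly proximal von Neumann algebras}, Duke Math. J. {\bf 172} (2023), 2821--2894.

\bibitem[Dr19]{Dr19} D. Drimbe: {\it Prime II$_1$ factors arising from actions of product groups}, J. Funct. Anal. {\bf 278} (2020); numbering as in arXiv:1904.06637.

\bibitem[Ge96]{Ge96} L. Ge: {\it Applications of free entropy to finite von Neumann algebras, II}, Ann. of Math. {\bf 147} (1998), 143--157.

\bibitem[Ho15]{Ho15} D. Hoff: {\it Von Neumann algebras of equivalence relations with nontrivial one-cohomology}, J. Funct. Anal. {\bf 270} (2016), 1501--1536.

\bibitem[HO13]{HO13} M. Hull, D. Osin: {\it Induced quasicocycles on groups with hyperbolically embedded subgroups}, Algebr. Geom. Topol. {\bf 13} (2013), 2635--2665.

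\bibitem[IM19]{IM19} Y. Isono, A. Marrakchi: {\it Tensor product decompositions and rigidity of full factors}, arXiv:1905.09974.

\bibitem[IPV10]{IPV10} A. Ioana, S. Popa, S. Vaes: {\it A class of superrigid group von Neumann algebras}, Ann. of Math. {\bf 178} (2013), 231--286.

\bibitem[Ma05]{Ma05} J. F. Manning: {\it Geometry of pseudocharacters}, Geom. Topol. {\bf 9} (2005), 1147--1185.

\bibitem[OP03]{OP03} N. Ozawa, S. Popa: {\it Some prime factorization results for type II$_1$ factors}, Invent. Math. {\bf 156} (2004), 223--234.

\bibitem[OP07]{OP07} N. Ozawa, S. Popa: {\it On a class of II$_1$ factors with at most one Cartan subalgebra}, Ann. of Math. {\bf 172} (2010), 713--749.

\bibitem[Os16]{Os16} D. Osin: {\it Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. {\bf 368} (2016), 851--888.

\bibitem[OTY26]{OTY26} D. Osin, K. Toyosawa, Z. Yang: {\it A paradoxical route from hyperbolic geometry to proper proximality}, arXiv:2609.21896.

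\bibitem[Oz03]{Oz03} N. Ozawa: {\it Solid von Neumann algebras}, Acta Math. {\bf 192} (2004), 111--117.

\bibitem[Oz04]{Oz04} N. Ozawa: {\it A Kurosh type theorem for type II$_1$ factors}, Int. Math. Res. Not. (2006), Art. ID 97560.

\bibitem[Pe06]{Pe06} J. Peterson: {\it $L^2$-rigidity in von Neumann algebras}, Invent. Math. {\bf 175} (2009), 417--433.

\bibitem[Po83]{Po83} S. Popa: {\it Orthogonal pairs of $*$-subalgebras in finite von Neumann algebras}, J. Operator Theory {\bf 9} (1983), 253--268.

\bibitem[Po01]{Po01} S. Popa: {\it On a class of type II$_1$ factors with Betti numbers invariants}, Ann. of Math. {\bf 163} (2006), 809--899.

\bibitem[Po03]{Po03} S. Popa: {\it Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I}, Invent. Math. {\bf 165} (2006), 369--408.

\bibitem[PV09]{PV09} S. Popa, S. Vaes: {\it Group measure space decomposition of II$_1$ factors and W$^*$-superrigidity}, Invent. Math. {\bf 182} (2010), 371--417.

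\bibitem[PV11]{PV11} S. Popa, S. Vaes: {\it Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of free groups}, Acta Math. {\bf 212} (2014), 141--198.

\bibitem[PV12]{PV12} S. Popa, S. Vaes: {\it Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. {\bf 694} (2014), 215--239.

\bibitem[Sc80]{Sc80} K. Schmidt: {\it Asymptotically invariant sequences and an action of $SL(2,\mathbb Z)$ on the $2$-sphere}, Israel J. Math. {\bf 37} (1980), 193--208.

\bibitem[Ta01]{Ta01} M. Takesaki: {\it Theory of Operator Algebras I}, Encyclopaedia Math. Sci. {\bf 124}, Springer, 2001.

\bibitem[Va10]{Va10} S. Vaes: {\it One-cohomology and the uniqueness of the group measure space decomposition of a II$_1$ factor}, Math. Ann. {\bf 355} (2013), 661--696.

\end{thebibliography}
\end{document}
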